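\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}
\newtheorem{corol}{Corollary}
\newtheorem{conj}{Conjecture}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\title{Transversals of long rectangular arrays}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
An $m\times n$ array is \emph{bounded} if none of its symbols occurs more than $n$ times. A transversal is a set of $m$ entries with distinct rows, columns and symbols. Stein conjectured that bounded arrays have transversals whenever $n>m$, and Drisko found counterexamples for $n\le 2m-2$. A conjecture of Aharoni, Berger, Kotlar and Ziv implies that there are no longer counterexamples.

Our results are these:
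(1)~The conjecture of Aharoni, Berger, Kotlar and Ziv is false, for $m=431$ and for all large $m$.
(2)~There are bounded arrays without transversals whose length is $n=(1-o(1))\,m\ln m/\ln\ln m$, so no linear bound on the length can repair Stein's conjecture.
(3)~For an absolute constant $C$, every bounded array with $n\ge Cm(1+\ln m)^2$ has a transversal. This remains true if cells may be empty, provided that each row has at least $n$ entries.
\end{abstract}

\section{Introduction}

Let $L$ be an array with $m$ rows. An \emph{entry} of $L$ is a triple $(r,c,s)$ such that the cell in row $r$ and column $c$ holds the symbol $s$. A \emph{partial transversal} is a set of entries of which no two agree in any coordinate. Its \emph{deficit} is the number of rows that it misses, and it is a \emph{transversal} if it misses none. We call an $m\times n$ array \emph{bounded} if no symbol occurs in it more than $n$ times. If there are $m$ symbols, each occurring exactly $n$ times, then we call it an \emph{equi-rectangle}. Figure~\ref{f:examples} shows two equi-rectangles. We write $[n]=\{1,\dots,n\}$.

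\begin{figure}[htp]
\centering
$\begin{array}{|c|c|c|c|}\hline
1&1&2&2\\\hline
2&2&3&3\\\hline
3&3&1&1\\\hline
\end{array}
\qquad\qquad
\begin{array}{|c|c|c|c|c|}\hline
\underline{\mathbf1}&1&2&2&1\\\hline
2&\underline{\mathbf2}&3&3&2\\\hline
3&3&1&1&\underline{\mathbf3}\\\hline
\end{array}$
\caption{\label{f:examples}Drisko's array for $m=3$ has no transversal (left). One more column creates a transversal (right).}
\end{figure}

In 1975, Stein \cite{Stein} made a series of conjectures to the effect that large partial transversals are forced by the frequencies of the symbols alone, with no need for the Latin property (see also the survey \cite{Wanless}). The best known of them says that every $n\times n$ equi-rectangle has a partial transversal of deficit $1$. Montgomery \cite{Mont} proved this for large Latin squares. However, Pokrovskiy and Sudakov \cite{PS} disproved it in general, and Chakraborti, Christoph, Hunter, Montgomery and Petrov \cite{CCHMP} showed that the least deficit can have order $\sqrt n$.

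Our subject is the conjecture that Stein made for rectangles, namely that every bounded $m\times n$ array with $n>m$ has a transversal. Define $\lambda(m)$ to be the least positive integer such that every bounded $m\times n$ array with $n\ge\lambda(m)$ has a transversal. Drisko \cite{Drisko} considered the $m\times(2m-2)$ array in which row $i$ consists of $m-1$ copies of $i$ followed by $m-1$ copies of $i+1$, modulo $m$. It has no transversal, so $\lambda(m)\ge2m-1$. He also proved that $2m-1$ columns do force a transversal if no symbol is repeated within a column. In the other direction, Akbari, Etesami, Mahini and Sharifi \cite{AEMS}, answering a question of Stein and Szab\'o \cite{SS}, showed that for $n\ge2m^3$ there is a transversal whenever no symbol occurs more than $(mn-1)/(m-1)$ times. In particular, $\lambda(m)\le2m^3$.

The entries of an array are the edges of a $3$-partite $3$-uniform hypergraph whose sides are the rows, the columns and the symbols. Aharoni, Berger, Kotlar and Ziv proposed that Drisko's theorem depends only on the degrees in this hypergraph.

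\begin{conj}[\cite{ABKZ}]\label{cj:ABKZ}
Let $H$ be a $3$-partite $3$-uniform hypergraph without repeated edges. Suppose that one side has $2m-1$ vertices, each of degree at least $m$, and that every other vertex has degree at most $2m-1$. Then $H$ has $m$ disjoint edges.
\end{conj}

This is the final conjecture in \cite{ABKZ}. A stronger form, which permits repeated edges, appears in the introduction to that paper. Taking the first side to be the set of columns, Conjecture~\ref{cj:ABKZ} predicts that every bounded $m\times(2m-1)$ array has a transversal. A companion conjecture in the last section of \cite{ABKZ} predicts the same for all $n\ge2m-1$, and hence that $\lambda(m)=2m-1$. The prediction is confirmed in \cite{ABKZ} for arrays on $m$ symbols in which no row contains a symbol more than twice. A weighted analogue of Drisko's theorem is known to fail \cite{ABBSZ}, but the weighted examples are not arrays.

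In Section~\ref{s:lower} we disprove Conjecture~\ref{cj:ABKZ} using equi-rectangles, and show that $\lambda(m)/m$ tends to infinity. In Section~\ref{s:upper} we show that $\lambda(m)=O(m\ln^2m)$. Together these results determine $\lambda(m)$ to within a factor of $O(\ln m\ln\ln m)$. Section~\ref{s:conclude} discusses what remains open.

\section{Long arrays without transversals}\label{s:lower}

We build our arrays from coloured digraphs. An \emph{$n$-network} is a finite acyclic directed multigraph, with arcs coloured by elements of $[n]$, that has the following properties.
\begin{itemize}
\item There is a \emph{source} $\alpha$ of in-degree $0$ and out-degree $n$, and a \emph{sink} $\omega$ of out-degree $0$.
\item At every other vertex the in-degree equals the out-degree (both may be $0$).
\item Arcs that leave the same vertex have different colours.
\end{itemize}
It follows that $\omega$ has in-degree $n$. Arcs that enter the same vertex are allowed to share a colour. The network is \emph{blocked} if every directed path from $\alpha$ to $\omega$ has two arcs of the same colour.

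\begin{lemm}\label{l:network}
Suppose that there is a blocked $n$-network with $v$ vertices other than its sink. Then for every $m$ there is an $m\times n$ equi-rectangle in which every partial transversal has deficit at least $\lfloor m/v\rfloor$.
\end{lemm}

\begin{proof}
First let $m=v$. Index the rows by the vertices other than $\omega$, and the columns by the colours. If an arc of colour $c$ leaves $u$, then put its head in cell $(u,c)$. Otherwise put $u$ in that cell. All $n$ colours leave $\alpha$, so $\alpha$ does not occur as a symbol. The symbol $\omega$ occurs $n$ times. A vertex $u\notin\{\alpha,\omega\}$ of out-degree $d$ occurs $n-d$ times in its own row and $d$ times elsewhere. Thus we have an equi-rectangle.

Suppose that it has a transversal. Put $u_0=\alpha$ and, for as long as $u_i\ne\omega$, let $u_{i+1}$ be the symbol that the transversal uses in row $u_i$. We have $u_1\ne u_0$. If $u_i\ne u_{i-1}$, then the symbol $u_i$ is used outside row $u_i$, so $u_{i+1}\ne u_i$. By induction, each of these entries corresponds to an arc from $u_i$ to $u_{i+1}$. The network is acyclic, so these arcs form a path that ends at $\omega$. Their colours are distinct because they are columns of a transversal. This is impossible in a blocked network.

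For general $m$, stack $\lfloor m/v\rfloor$ copies of this array on disjoint sets of symbols, and fill each remaining row with a new symbol of its own. Any partial transversal misses a row of each copy.
\end{proof}

We therefore want blocked networks with few vertices. We will label the vertices by sets of colours, in such a way that every path from $\alpha$ to a vertex labelled $J$ uses all of the colours in $J$. That vertex can then send $|J|$ arcs to the sink without spoiling the blocked property. Labels of size at most $3$ are enough to pass Drisko's bound.

\begin{theo}\label{t:431}
There is a $431\times861$ equi-rectangle with no transversal. Hence Conjecture~\ref{cj:ABKZ} is false.
\end{theo}

\begin{proof}
We begin with an $864$-network. For each $J\subseteq[12]$ with $|J|\le3$, take the number of vertices labelled $J$ that is given in Table~\ref{tab:431}. Together with $\alpha$, this makes $1+72+72+66+220=431$ vertices other than $\omega$.

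\begin{table}[htp]
\centering
\begin{tabular}{@{}ccccc@{}}\toprule
$|J|$ & labels & vertices per label & out-degree of a vertex & arcs entering a label\\\midrule
0 & 1 & 72 & 12 & 864\\
1 & 12 & 6 & 12 & $1\cdot72$\\
2 & 66 & 1 & 12 & $2\cdot6$\\
3 & 220 & 1 & 3 & $3\cdot1$\\\bottomrule
\end{tabular}
\caption{\label{tab:431}The network in the proof of Theorem~\ref{t:431}.}
\end{table}

The source sends one arc of each colour in $[864]$ to the vertices labelled $\emptyset$. A vertex labelled $J$ sends an arc of colour $c$ to $\omega$ for each $c\in J$. If $|J|\le2$, then it also sends an arc of colour $c$ to some vertex labelled $J\cup\{c\}$, for each $c\in[12]\setminus J$. The table shows that equally many arcs enter and leave the set of vertices with any given label. We may therefore choose the heads of the arcs so that each labelled vertex has equal in-degree and out-degree.

A path from $\alpha$ to a vertex labelled $J$ uses every colour in $J$, and every arc from that vertex to $\omega$ has its colour in $J$. So the network is blocked. Its arcs split into $864$ paths from $\alpha$ to $\omega$. Deleting the arcs of the three paths that start with the colours $862$, $863$ and $864$ leaves a blocked $861$-network, to which we apply Lemma~\ref{l:network}.

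In the hypergraph of the resulting array, the $861=2\cdot431-1$ columns have degree $431$, while the rows and symbols have degree $861$. There is no repeated edge and there are no $431$ disjoint edges.
\end{proof}

With larger labels it is convenient to let a flow take care of the rounding.

\begin{lemm}\label{l:subsets}
Let $1\le t<q\le n$ be integers. There is a blocked $n$-network in which the number of vertices other than the sink is at most
\[
1+\frac nt+\frac{tn}{q-t}+\sum_{j=0}^t\binom qj.
\]
\end{lemm}

\begin{proof}
Define
\[
w_j=\bigg\lceil\frac{n}{(q-j)\binom qj}\bigg\rceil\quad(0\le j<t),\qquad
w_t=\bigg\lceil\frac{n}{t\binom qt}\bigg\rceil.
\]
Form an auxiliary digraph on $\alpha$, $\omega$ and the subsets $J\subseteq[q]$ with $|J|\le t$. It has an arc of capacity $n$ from $\alpha$ to $\emptyset$, an arc of capacity $w_{|J|}$ from $J$ to $J\cup\{c\}$ whenever $|J|<t$ and $c\in[q]\setminus J$, and an arc of capacity $tw_t$ from each $t$-set to $\omega$. Send $n$ units of flow from $\alpha$, dividing the flow at each set equally between the arcs that leave it. By symmetry, $n/\binom qj$ units pass through each $j$-set, so no capacity is exceeded. As the capacities are integers, there is also an integral flow of value $n$. Fix one.

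Now replace each set $J$ by $w_{|J|}$ vertices labelled $J$, and replace each unit of flow on an arc by a coloured arc, as follows.
\begin{itemize}
\item The $n$ arcs that leave $\alpha$ get different colours.
\item The at most $w_{|J|}$ arcs from $J$ to $J\cup\{c\}$ all get colour $c$, and have different vertices labelled $J$ as their tails.
\item The at most $tw_t$ arcs from a $t$-set $J$ to $\omega$ get different pairs (tail, colour), where the tail is labelled $J$ and the colour is in $J$.
\end{itemize}
Flow is conserved at $J$, so the arcs entering $J$ can be shared among the vertices labelled $J$ to make each in-degree equal to the corresponding out-degree. The result is an $n$-network. A path from $\alpha$ to $\omega$ whose last label is $J$ has used every colour in $J$ before its final arc, so the network is blocked. It has $1+\sum_{j=0}^t\binom qjw_j$ vertices other than $\omega$, which is at most the stated number.
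\end{proof}

\begin{theo}\label{t:lower}
Fix $0<\eps<1$. For all sufficiently large $n$ and all $m$, there is an $m\times n$ equi-rectangle in which every partial transversal has deficit at least
\[
\bigg\lfloor(1-\eps)\,\frac mn\cdot\frac{\ln n}{\ln\ln n}\bigg\rfloor.
\]
\end{theo}

\begin{proof}
Use Lemma~\ref{l:subsets} with $t=\lfloor(1-\eps/2)\ln n/\ln\ln n\rfloor$ and $q=\lceil t^2\ln t\rceil$. Then $tn/(q-t)=o(n/t)$ and
\[
\sum_{j=0}^t\binom qj\le\Big(\frac{eq}t\Big)^t=\exp\big((1+o(1))\,t\ln t\big)\le n^{1-\eps/2+o(1)}=o(n/t).
\]
So the network has at most $(1+o(1))n/t$ vertices, and Lemma~\ref{l:network} finishes the proof.
\end{proof}

Since $\ln n/\ln\ln n$ is eventually increasing, we obtain the following.

\begin{corol}\label{c:lower}
Fix $0<\eps<1$ and let $m$ be sufficiently large. For every $n$ with $m\le n\le(1-\eps)\,m\ln m/\ln\ln m$, some $m\times n$ equi-rectangle has no transversal. For $n=2m-1$, the least deficit of a partial transversal can be as large as $(\frac12-o(1))\ln m/\ln\ln m$.
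\end{corol}

\section{Transversals in longer arrays}\label{s:upper}

We next show that the examples in Corollary~\ref{c:lower} cannot be lengthened very much. It costs nothing to allow empty cells. Throughout this section, $L$ is an array with $m$ rows and $N$ columns in which each row has exactly $n$ entries and no symbol occurs more than $n$ times. Bounded arrays are the case $N=n$.

By a \emph{matching} we mean a set of entries with distinct rows and distinct symbols, in which columns may repeat. Its deficit is again the number of rows that it misses. Our plan is to enlarge a matching by random augmenting paths while reading each column only once. There are two obstacles. The columns that remain unread need not contain the symbols in the right proportions, and even a single path is sampled without replacement. We deal with these in Lemmas~\ref{l:half} and~\ref{l:switch} respectively.

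A \emph{weighting} on a set $A$ of columns gives a weight $x_{rc}\ge0$ to each cell $(r,c)$ with $c\in A$, in such a way that empty cells have weight $0$, each row has total weight $1$, and each symbol has total weight at most $1$. Its \emph{cost} is $\sum_r z_r$, where $z_r=\max_{c\in A}x_{rc}$. Giving weight $1/n$ to every entry of $L$ produces the \emph{uniform} weighting, which has cost $m/n$. Any weighting on $A$ extends by zeros to a weighting of the same cost on any superset of $A$.

Given a weighting $x$ on $A$ and a matching $F$ of positive deficit, we define a \emph{search}, which reads a sequence of columns from $A$. Its state is either a row or the absorbing state ``finished''. It starts in a row chosen uniformly from those missed by $F$. When it is in row $r$ and reads column $c$, it stays where it is with probability $1-x_{rc}/z_r$. Otherwise it \emph{takes} the entry $(r,c,s)$. In that case it moves to the row in which $F$ uses the symbol $s$, or finishes if there is no such row. The matching $F$ is not changed during the search.

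Suppose that the search finishes. By erasing loops from its trajectory, we obtain distinct rows $r_0,\dots,r_p$ and a taken entry in each of them. Here $F$ misses $r_0$, the entry taken in $r_i$ has the symbol that $F$ uses in $r_{i+1}$ for $i<p$, and the entry taken in $r_p$ has a symbol that $F$ does not use. Replacing the entries of $F$ in $r_1,\dots,r_p$ by these $p+1$ entries gives a matching whose deficit is smaller by $1$. We call this \emph{augmenting} $F$.

The search is a weighted form of the alternating random walk of Goel, Kapralov and Khanna \cite{GKK}, and the next lemma adapts their bound on its length.

\begin{lemm}\label{l:walk}
Let $F$ have deficit $k\ge1$ and let $x$ be a weighting on $A$ of cost $Z$. If the search reads independent uniformly random columns of $A$, then the expected number of columns that it reads in order to finish is at most $|A|Z/k$.
\end{lemm}

\begin{proof}
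In row $r$, each column that is read leads to an entry being taken with probability $1/(|A|z_r)$. Hence a visit to $r$, which we regard as ending when an entry is taken, lasts for $|A|z_r$ columns on average. The entry taken lies in column $c$ with probability $x_{rc}$.

Let $u_j(r)$ be the expected number of visits to $r$ among the first $j$ visits of the search. We claim that $u_j(r)\le1/k$. If $F$ misses $r$, then only the first visit can be to $r$, so $u_j(r)=1/k$ for all $j\ge1$. If $F$ uses the symbol $s$ in row $r$, then $u_1(r)=0$ and, by induction,
\[
u_{j+1}(r)=\sum_{(r',c,s)}u_j(r')\,x_{r'c}\le\frac1k,
\]
where the sum is over the entries with symbol $s$. This proves the claim. So the expected total length of all the visits is at most $\sum_r|A|z_r/k$.
\end{proof}

For the rest of the section we put
\[
h=1+\ln m,\qquad T=\lceil8hmN/n\rceil\le9hmN/n.
\]
We call a set of columns \emph{good} if it has a weighting of cost at most $8T/N$. Supersets of good sets are good.

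\begin{lemm}\label{l:half}
If $T\le N/4$, then a uniformly random set of $\lceil N/2\rceil$ columns is good with probability at least $3/4$.
\end{lemm}

\begin{proof}
Consider the following procedure. Start with the empty matching, and repeatedly search and augment, using the uniform weighting and independent uniformly random columns $c_1,c_2,\dots$ of $L$. By Lemma~\ref{l:walk}, the expected number of columns needed to reach deficit $0$ is at most $\sum_{k=1}^mNm/(nk)\le T/8$. Say that the procedure \emph{succeeds} if it reaches deficit $0$ using only $c_1,\dots,c_T$. By Markov's inequality, it succeeds with probability at least $7/8$.

Let $A$ be a uniformly random set of $\lceil N/2\rceil$ columns. We couple $c_1,\dots,c_T$ with $A$ so that all of them lie in $A$. Suppose that $j$ distinct columns have appeared so far. Let the next term be each of those columns with probability $1/N$, and each other column of $A$ with probability $(1-j/N)/(|A|-j)$. The likelihood of an initial sequence is the same for all sets $A$ that contain its terms. So, conditional on that sequence, $A$ is uniform among such sets, and every column that has not appeared comes next with probability $(1-j/N)/(N-j)=1/N$. Hence $c_1,\dots,c_T$ are independent and uniform when we do not condition on $A$. On the other hand, conditional on $A$ and on the history of the procedure, no column comes next with probability more than $1/(|A|-T)\le4/N$.

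By Markov's inequality again, with probability at least $3/4$ the set $A$ satisfies $\Pr(\text{success}\mid A)\ge1/2$. Fix such an $A$. Let $x_{rc}$ be the probability, conditional on $A$ and on success, that the final matching uses cell $(r,c)$. This is a weighting on $A$, because it is an average of matchings of deficit $0$ that lie in $A$. Let $\tau_r$ be the expected number, conditional on $A$, of times $i\le T$ at which the procedure reads $c_i$ while in row $r$. Cell $(r,c)$ can be used only if column $c$ is read at one of those times. Therefore
\[
x_{rc}\le2\cdot\frac4N\cdot\tau_r\qquad\text{for every }c\in A.
\]
Since $\sum_r\tau_r\le T$, the cost of $x$ is at most $8T/N$.
\end{proof}

Once $F$ and $x$ are fixed, a search has only $m+1$ states, so it retains little information about which columns it has read. We exploit this through a version of the streaming switching lemma from cryptography. That lemma was introduced by Jaeger and Tessaro \cite{JT}, whose use of relative entropy we follow; see Dinur \cite{Dinur} for a sharper form. The facts about entropy $H$ and relative entropy $D$ that we use can be found in \cite{CT}.

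\begin{lemm}\label{l:switch}
Consider a process with at most $K$ states that reads elements of a set $A$ of size $a$. Its initial state is independent of its input, and each new state is a function of the old state, the element read and fresh independent randomness. Let $\ell\le a/2$. Let $X_\ell$ be the state after reading the first $\ell$ terms of a uniformly random ordering of $A$, and let $Y_\ell$ be the state after reading $\ell$ independent uniform elements of $A$. Then the total variation distance between the distributions of $X_\ell$ and $Y_\ell$ is at most
\[
\sqrt{\frac\ell a\ln\big(K(a+1)\big)}.
\]
\end{lemm}

\begin{proof}
Fix $i$ with $0\le i<\ell$. Let $W$ be the set of elements of $A$ that are not among the first $i$ terms of the ordering. Put $p=(a-i)/a$ and $p_c=\Pr(c\in W\mid X_i)$, so that $\sum_cp_c=ap$. Conditional on $X_i$, the next term is $c$ with probability $p_c/(a-i)$. The data processing inequality and the chain rule give
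\begin{equation}\label{e:chain}
D(X_{i+1}\,\|\,Y_{i+1})\le D(X_i\,\|\,Y_i)+\frac1{a-i}\,\E\sum_{c\in A}p_c\ln\frac{p_c}p.
\end{equation}
The last term vanishes if $i=0$, so assume that $i\ge1$. Let $\eta$ denote the binary entropy function. Subadditivity of entropy and the standard estimate $\binom ai\ge e^{a\eta(p)}/(a+1)$ show that
\[
\E\sum_c\eta(p_c)\ge H(W\mid X_i)\ge\ln\binom ai-\ln K\ge a\eta(p)-\ln\big(K(a+1)\big).
\]
Also, since $\sum_cp_c=ap$,
\[
a\eta(p)-\sum_c\eta(p_c)=\sum_cp_c\ln\frac{p_c}p+\sum_c(1-p_c)\ln\frac{1-p_c}{1-p},
\]
and the final sum is non-negative by Jensen's inequality. Hence the last term of \eqref{e:chain} is at most $(2/a)\ln(K(a+1))$. As $D(X_0\,\|\,Y_0)=0$, summing over $i$ gives $D(X_\ell\,\|\,Y_\ell)\le(2\ell/a)\ln(K(a+1))$. The lemma now follows from Pinsker's inequality.
\end{proof}

\begin{theo}\label{t:upper}
Let $n\ge2\cdot10^5\,m(1+\ln m)^2$ be an integer. Let $L$ be an array with $m$ rows, possibly with empty cells, in which each row has at least $n$ entries and no symbol occurs more than $n$ times. Then $L$ has a transversal.
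\end{theo}

\begin{proof}
By erasing entries and discarding empty columns, we may assume that each row has exactly $n$ entries and that the number $N$ of columns satisfies $n\le N\le mn$. We will need the inequalities
\begin{equation}\label{e:const}
16T\le\frac N4,\qquad 64Th+4m\le\frac N8,\qquad \frac{32T}N\ln\big((m+1)(N+1)\big)\le\frac1{16}.
\end{equation}
The second holds because $64Th+4m\le580h^2mN/n$, and it implies the first. The left side of the third is at most $864hm\ln(n+1)/n$. This decreases as $n$ grows, and at $n=2\cdot10^5mh^2$ we have $\ln(n+1)\le13h$, so it is at most $864\cdot13/(2\cdot10^5)<1/16$.

Put the columns in a uniformly random order. We read them in that order, and maintain a partial transversal $F$ that lies in the columns already read. Initially $F$ is empty. At any stage, let $k$ be the deficit of $F$ and let $A$ be the set of unread columns. We stop if $k=0$, if $|A|<N/2$, or if $A$ is not good. Otherwise we play a \emph{round}, as follows. Choose a weighting on $A$ of cost at most $8T/N$, by a rule that depends only on the set $A$. Feed the next $\ell_k=\lceil16T/k\rceil$ columns to the search for $F$ and this weighting. If the search finishes, then augment $F$. The entries taken lie in different columns, none of which was read before the round, so $F$ remains a partial transversal.

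Condition on everything that has happened before a given round. This fixes $F$, $A$ and the weighting, and leaves the order of $A$ uniformly random. If the search read independent uniform columns of $A$, then by Lemma~\ref{l:walk} it would need at most $8T/k$ of them on average. It would therefore finish within $\ell_k$ columns with probability at least $1/2$. Now $\ell_k\le16T$ and $N/2\le|A|\le N$. So \eqref{e:const} and Lemma~\ref{l:switch}, with $K=m+1$, show that the actual search finishes with probability at least $1/2-1/4=1/4$.

It follows that, for each $k$, the expected number of rounds played at deficit $k$ is at most $4$. Hence the expected number of columns read before we stop is at most
\[
4\sum_{k=1}^m\ell_k\le64Th+4m\le\frac N8.
\]
With probability at least $3/4$, then, we read at most $N/2$ columns. By Lemma~\ref{l:half}, with probability at least $3/4$ the last $\lceil N/2\rceil$ columns in the order form a good set. Consider an outcome in which both events occur. When we stop, $A$ contains the last $\lceil N/2\rceil$ columns, so $A$ is good and $|A|\ge N/2$. The only remaining reason for stopping is that $k=0$, which means that $F$ is a transversal.
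\end{proof}

Combining Corollary~\ref{c:lower} with Theorem~\ref{t:upper} locates the length at which Stein's conjecture becomes true.

\begin{corol}\label{c:both}
As $m\to\infty$,
\[
(1-o(1))\,\frac{m\ln m}{\ln\ln m}\le\lambda(m)=O(m\ln^2m).
\]
\end{corol}

\section{Concluding remarks}\label{s:conclude}

In Drisko's theorem, the requirement that no column repeats a symbol cannot be replaced by a bound on the frequencies of the symbols. Under that weaker hypothesis, the number of columns needed for a transversal is superlinear in $m$ (Corollary~\ref{c:lower}), although it exceeds $m$ by only a polylogarithmic factor (Theorem~\ref{t:upper}).

We have not found the exact order of $\lambda(m)$. Both bounds reflect how much a single row can reveal about the columns used to reach it. The construction in Lemma~\ref{l:subsets} arranges for a row to determine about $\ln m/\ln\ln m$ of those columns, while Lemma~\ref{l:switch} rests on the fact that a row carries only $O(\ln m)$ bits of information. The proof of Theorem~\ref{t:upper} also pays for a harmonic sum twice, and discards every column that it reads. These losses suggest that the lower bound is nearer the truth.

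\begin{conj}
$\lambda(m)=\Theta(m\ln m/\ln\ln m)$.
\end{conj}

It would also be worthwhile to know how large the least deficit can be in a bounded $m\times(2m-1)$ array. Our examples reach $(\frac12-o(1))\ln m/\ln\ln m$, whereas square arrays can reach order $\sqrt m$ \cite{CCHMP}. We do not know whether doubling the number of columns always reduces the least deficit to a power of $\ln m$.

Finally, we made no attempt to minimise the number of rows in Theorem~\ref{t:431}. What is the least $m$ for which $\lambda(m)>2m-1$?

\end{document}
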